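\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,bm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\Cp}{\mathbb C_p}
\newcommand{\oq}{\overline{\mathbb Q}}
\newcommand{\OO}{\mathcal O}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fl}{\mathfrak l}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fb}{\mathfrak b}
\newcommand{\id}{\mathrm{id}}
\newcommand{\one}{\mathbf 1}
\newcommand{\bt}{\mathbf t}
\newcommand{\bw}{\mathbf w}
\newcommand{\Ray}{\mathrm{Ray}}

\title{Coleman's formula beyond Fermat curves: quadratic characters of totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
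\maketitle

\begin{abstract}
Kashio and Yoshida conjectured that Coleman's formula for Fermat curves extends to all CM-fields, with $p$-adic multiple gamma functions in place of Morita's function.
We prove this, modulo algebraic numbers, for the quadratic character of an arbitrary CM-field $K$ and any odd non-split prime.
The result gives the Frobenius action on each period $p_{K,p}(\sigma,\sigma)$ separately.
The proof compares $p$-adic theta functions on a Shimura curve with a measure-valued cocycle of $\mathrm{PGL}_2$.
\end{abstract}

\section{Introduction}

Let $p$ be an odd prime. We fix embeddings $\oq\hookrightarrow\mathbb C,\Cp$, and all number fields are subfields of $\oq$.
Consider first an imaginary quadratic field of discriminant $-N$, with character $\chi$, class number $h$ and $w$ roots of unity.
Let $\omega,\eta$ be eigenforms of the first and second kind on an elliptic curve with CM by this field.
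If $p$ is inert, the crystalline Frobenius sends $\omega$ to a multiple $\beta\eta$. Modulo $\oq^\times$ we have
\begin{align*}
&\text{Chowla--Selberg:}&& \int_\gamma\omega\Big/\int_\gamma\eta\equiv\prod_{a=1}^{N-1}\Gamma(\tfrac aN)^{\frac{w\chi(a)}{2h}},\\
&\text{Ogus \cite{Og}:}&& \beta\equiv\prod_{a=1}^{N-1}\Gamma_p(\tfrac aN)^{\frac{w\chi(a)}{4h}}.
\end{align*}
Coleman's formula for Fermat curves \cite{Co} extends the second line to CM-fields that are abelian over $\Q$.
For other CM-fields, Yoshida \cite{Yo} conjectured a generalization of the first line, and Kashio and Yoshida \cite{KY1,KY2,Ka1} one of the second.
As Kashio points out in \cite{Ka4}, the obstacle is that no substitute for the family of Fermat curves is known.
We show that for quadratic characters a Shimura curve is enough.

From now on $K$ is any CM-field, $F$ is its maximal real subfield, $d=[F:\Q]$, $\chi$ is the character of $K/F$, and $\rho$ is complex conjugation.
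Let $\fp$ be the prime of $F$ induced by $F\subset\Cp$. We assume that
\begin{center}
$\fp$ is inert or ramified in $K$.
\end{center}
Nothing is assumed about the other primes above $p$.

\begin{dfn}\label{beta}
Let $\Xi$ be a CM-type of $K$ containing $\id$, and put $\Xi':=\Xi-\id+\rho$.
Let $A,A'$ be abelian varieties over $\oq$ of types $\Xi,\Xi'$.
Let $\omega,\omega'$ be non-zero classes in their first de Rham cohomology over $\oq$ on which $K$ acts through $\id$.
Since $\id$ and $\rho$ induce the same prime of $K$, the theorems of Shimura--Taniyama and Tate give a $K$-linear isogeny $f\colon\bar A'\to\bar A$ of the reductions over $\overline{\mathbb F}_p$, unique up to $K^\times$.
Identifying crystalline and de Rham cohomology, we define $\beta\in\overline{\Q}_p^\times/\oq^\times$ by
\[ f^*\omega=\beta\,\omega'. \]
\end{dfn}

Let $\ff$ be an ideal divisible by $\fp$ and by the conductor of $\chi$, and let $C_\ff$ be the narrow ray class group.
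The Kashio--Yoshida invariant $X_p(c)$ of $c\in C_\ff$ is a finite sum of $p$-adic log multiple gamma values with correction terms (see \S\ref{secX}). Put
\[ X_p(\chi):=\sum_{c\in C_\ff}\chi(c)X_p(c). \]
Let $L_\ff(s,\chi)$ be the $L$-function without its Euler factors at the primes dividing $\ff$.
We write $\log_p$ for Iwasawa's logarithm, and $\exp_p$ for an extension of the exponential series to a homomorphism on $\Cp$.

\begin{thm}\label{main}
We have
\[ \beta^{L_\ff(0,\chi)}\equiv\exp_p\bigl(X_p(\chi)\bigr)\mod\oq^\times. \]
\end{thm}

The exponent is a non-zero rational number if no prime dividing $\ff$ splits in $K$, so the theorem determines $\beta$.
For $F=\Q$ and inert $p$ it is Ogus' formula.

Let $p_{K,p}$ be the $p$-adic period symbol, with values in Fontaine's ring, and let $\Phi_\tau=\Phi_{\mathrm{cris}}^{\deg\tau}\otimes\tau$ be the action of the Weil group on $B_{\mathrm{cris}}\overline{\Q}_p$, as in \cite[\S2]{Ka4}.

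\begin{thm}\label{rec}
Put
\[ \Gamma(\chi):=\frac{\bigl((2\pi i)_p\,p_{K,p}(\id,\id)^2\bigr)^{L_\ff(0,\chi)}}{\exp_p(X_p(\chi))}. \]
Then $\Phi_\tau(\Gamma(\chi))\equiv\Gamma(\chi)^{\chi(\tau)}\bmod\oq^\times$ for every $\tau$ in the Weil group of $F_\fp$.
\end{thm}

Applied to the conjugate field $\sigma(K)$, the theorem covers $p_{K,p}(\sigma,\sigma)$ for every $\sigma$ that induces a non-split prime.

\begin{rmk}
Theorem \ref{rec} is the $\chi$-component of Kashio's reciprocity law {\rm\cite[Conjecture 4]{Ka1}}, read modulo $\oq^\times$.
In that paper the law is proved for $F=\Q$, and in some cases where the ray class field is abelian over $\Q$.
We know of no earlier proof for a non-abelian CM-field at a non-split prime.
For split $\fp$ the corresponding problem concerns Gross--Stark units; see {\rm\cite{KY1,DK}}.

We do not prove the whole conjecture. Characters of higher order are not treated.
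Nor do we determine the algebraic factor, which the conjecture predicts up to roots of unity in terms of complex periods.
\end{rmk}

Both sides of Theorem \ref{main} will be compared with one convergent series $\sum O(\kappa)\log_p\kappa$ over the totally negative $\kappa\in F$.
On a $p$-adically uniformized Shimura curve, this series is the self-pairing of a principal CM divisor, and $\beta$ arises from the tangent spaces along the divisor.
For the Hilbert modular group, the same series comes from a coboundary, and $X_p(\chi)$ arises from the cusps.

Several ideas are borrowed.
The matching of a split with a non-split torus is that of Jacquet's relative trace formula \cite{Ja}.
Self-intersections of CM points yield heights in the proofs of the averaged Colmez conjecture \cite{AGHM,YZ}.
CM values of $p$-adic theta functions were studied, for $F=\Q$ and two different CM-fields, in \cite{GD,Da}.
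Our cocycle is modelled on the winding cocycle of Darmon--Pozzi--Vonk \cite{DPV} and on the formalism of Spie\ss\ \cite{Sp}.
Its behaviour at a cusp is a measure-valued form of Nori's topological description of partial zeta values \cite{No}.

In \S\ref{sec2} we reduce Theorem \ref{rec} to Theorem \ref{main} and write $X_p(\chi)$ as an integral.
In \S\ref{sec3} we define the series, relate it to $\beta$, and prove Theorem \ref{main} assuming Proposition \ref{split}.
That proposition is proved in \S\ref{sec4}.

\section{Period symbols and class invariants}\label{sec2}

We write $x\sim y$ if $x-y$ lies in the $\Q$-vector space $\log_p\oq^\times$.
Since $\ker\log_p\subset\oq^\times$, Theorem \ref{main} says that
\begin{equation}\label{goal}
L_\ff(0,\chi)\log_p\beta\sim X_p(\chi).
\end{equation}

\subsection{The $p$-adic period symbol}

Take non-zero rational $1$-cycles $\gamma,\gamma'$ on $A,A'$. By the defining properties of $p_{K,p}$,
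\[ \Pi:=\int_{\gamma,p}\omega\Big/\int_{\gamma',p}\omega'\equiv(2\pi i)_p\,p_{K,p}(\id,\id)^2\mod\oq^\times. \]
Theorem \ref{main} gives $\Gamma(\chi)\equiv(\Pi/\beta)^{L_\ff(0,\chi)}$. So Theorem \ref{rec} follows from it and the next lemma.

\begin{lmm}
For $\tau$ in the Weil group of $F_\fp$ we have $\Phi_\tau(\Pi/\beta)\equiv(\Pi/\beta)^{\chi(\tau)}\bmod\oq^\times$.
\end{lmm}

\begin{proof}
The maps $\int_{\gamma,p}$ and $\int_{\gamma',p}\circ f^*$ from $H^1_{\mathrm{cris}}(\bar A)$ to $B_{\mathrm{cris}}$ commute with Frobenius.
By the crystalline comparison theorem, each generates $\mathrm{Hom}(H^1_{\mathrm{cris}}(\bar A),B_{\mathrm{cris}})$ freely over $K\otimes B_{\mathrm{cris}}$.
Their ratio is therefore a unit $u\in K\otimes B_{\mathrm{cris}}$ fixed by $1\otimes\Phi_{\mathrm{cris}}$.
Its components satisfy $u_\id=\Pi/\beta$ and $\Phi_\tau(u_\id)=u_{\tau|_K}$.

It remains to see that $u_\id u_\rho$ is algebraic.
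On each of $A,A'$, the product of the periods for $\id$ and $\rho$ lies in $(2\pi i)_p\oq^\times$.
Moreover $f$ respects $K$-compatible polarizations up to a factor in $F^\times$, so the product of $\beta$ and its analogue for $\rho$ is algebraic.
\end{proof}

\subsection{Class invariants and Shintani measures}\label{secX}

Let $\OO$ be the ring of integers of $F$ and $E$ the group of totally positive units.
Put $V=F\otimes\mathbb R=\mathbb R^d$ and $V_+=\mathbb R_{>0}^d$.
Let $\A_f$ be the ring of finite adeles of $F$, and $\A$ the same ring without its $\fp$-component.
We view $\chi=\prod\chi_v$ also as an idele class character.
On each $F_v^\times$ we use the Haar measure that gives $\OO_v^\times$ volume $1$.

The definition of $X_p(c)=G_p+V_p+W_p$ uses a Shintani domain $D$ and an integral ideal $\fb$, divisible by $\ff$, in the narrow class of $c$.
We need the following facts from \cite[\S2]{Ka1} and \cite[\S\S2,\,4]{Ka2}. The sums run over the $z\in D$ with $\OO\supset z\fb\in c$.
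\begin{enumerate}
\item[(X1)] The series $\sum z^{-s}$ is a finite sum of Barnes zeta functions $\zeta(s,\bm v,z)$, and $G_p$ is the corresponding sum of the values $L\Gamma_p(z,\bm v)=\zeta_p'(0,\bm v,z)$.
Here $\zeta_p$ interpolates $(\langle z\rangle/z)^k\zeta(-k,\bm v,z)$ at $s=-k\le0$, where $\langle z\rangle$ is the principal unit part of $z$.
\item[(X2)] $W_p\sim0$. The complex counterpart of $V_p$ is a fixed rational combination of the numbers
\[ \frac{d}{ds}\Big|_{s=0}\sum\bigl((\iota(z)\iota'(z))^{-s}-\iota(z)^{-s}-\iota'(z)^{-s}\bigr), \]
for pairs $\iota\ne\iota'$ of real embeddings.
It has the form $\sum a_i\log\epsilon_i$ with $a_i\in F$ and $\epsilon_i\in E$, and $V_p=\sum a_i\log_p\epsilon_i$.
\item[(X3)] Modulo $\Q\log_pE$, the value $X_p(c)$ is independent of $D$ and $\fb$.
\end{enumerate}

Fix an $E$-invariant rational simplicial fan covering $V_+$, finite modulo $E$ (see \cite{AMRT}).
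Let $\bm v_j=(v_{j1},\dots,v_{jd})$ run over representatives of its $d$-dimensional cones.
The generators are primitive in $\OO$ and are listed in increasing order as real numbers. This ordering is $E$-invariant.

Let $e_1=(1,0,\dots,0)$. It lies in no proper subspace spanned by elements of $F$.
Let $P_j^\pm$ be the set of $x\in V$ such that $x\mp\varepsilon e_1$ lies in the open parallelepiped spanned by $\bm v_j$ for all small $\varepsilon>0$.
The same rule applied to the cones defines two Shintani domains $D^\pm\subset V_+$, each a union of open cones of the fan (cf.\ \cite{CDG}).

Let $q\ge5$ be a prime that splits completely in $K$ and is prime to $p$, $\ff$ and all $v_{ji}$. Fix a prime $\fq\mid q$ of $F$.
Let $\mathcal S_0$ be the module of $\Z_{(p)}$-valued Schwartz functions on $\A_f$ which, in the variables above $q$, are supported on $\OO\otimes\Z_q$, factor through $\OO/\fq$, and have sum zero over $\OO/\fq$.
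Write $(\bt_v\Psi)(b)=\Psi(b-v)$.

If $v\in\OO$ is prime to $\fq$, then $1-\bt_v$ is invertible on $\mathcal S_0$.
Indeed, for a given $\Psi$ there is an integer $M$ prime to $q$ such that $\bt_{Mv}$ acts on $\Psi$ only through $\OO/\fq$. Then
\begin{equation}\label{inv}
(1-\bt_v)^{-1}\Psi=-\frac1q\sum_{k=0}^{M-1}\sum_{i=0}^{q-1}i\,\bt_{(k+iM)v}\Psi .
\end{equation}
Suppose that $\Psi\in\mathcal S_0$ is supported on $\{b_\fp\ne0\}$. Following Cassou-Nogu\`es \cite{CN}, define a $\Z_{(p)}$-valued measure on $F_\fp^\times$ by
\begin{equation}\label{nu}
\int\psi\,d\nu_\Psi^\pm:=\sum_j\sum_{b\in F\cap P_j^\pm}\Bigl(\prod_{i=1}^d(1-\bt_{-v_{ji}})^{-1}(\psi\Psi)\Bigr)(b)
\end{equation}
for locally constant $\psi$. This is the Abel sum of $\psi\Psi$ over $D^\pm$. Put
\[ I^\pm(\Psi):=\int\log_pz\;d\nu^\pm_\Psi(z), \]
and extend the notation to rational multiples of $\Psi$.

Let $\chi_\ff$ be $\chi$ on the integral ideals prime to $\ff$, and $0$ on all other fractional ideals.
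The next lemma is a variant of the comparison in \cite{Ka3}.

\begin{lmm}\label{smooth}
Let $\mathcal B$ be a set of fractional ideals prime to $q$ that represents the narrow class group.
Let $\Psi_{\mathcal B}\in\mathcal S_0$ take the value $\sum_{\fb\in\mathcal B}\chi_\ff(z\fb)\,(1-q\one_{\fq\OO_\fq}(z))$ at each totally positive $z\in F$. Then
\[ I^\pm(\Psi_{\mathcal B})\sim(q-1)X_p(\chi). \]
\end{lmm}

\begin{proof}
Take a sufficiently divisible integer $N>0$.
Compute $X_p(\chi)$ with $D^\pm$ and the ideals $N\mathcal B$, compute it again with $D^\pm$ and $N\fq^{-1}\mathcal B$, and subtract $q$ times the second expression from the first.
By (X3) the result is $\sim(1-q)X_p(\chi)$.
Since $\chi(\fq)=1$, the corresponding combination of Dirichlet series is
\[ Z((s_\iota)_\iota)=\sum_{z\in F\cap D^\pm}\Psi_{\mathcal B}(z)\prod_\iota\iota(z/N)^{-s_\iota}. \]
By (\ref{inv}), the generating function $\sum\Psi_{\mathcal B}(z)e^{-\mathrm{Tr}(zx)}$ is smooth and rapidly decreasing on the closure of $V_+$.
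Hence $Z$ is entire in $(s_\iota)$, and the derivatives in (X2) vanish for this combination.
By Baker's theorem its $V_p$-term vanishes too.

The Taylor coefficients of the generating function at $0$ are the moments of $\nu^\pm_{\Psi_{\mathcal B}}$, and this remains true after multiplying $\Psi_{\mathcal B}$ by a locally constant function of $z\in F_\fp$.
So by (X1) the combination of the functions $\zeta_p$ equals $\int\langle z/N\rangle^{-s}d\nu^\pm_{\Psi_{\mathcal B}}$.
Its derivative at $s=0$ is $\sim-I^\pm(\Psi_{\mathcal B})$, because the total mass is rational.
\end{proof}

For a prime $v\nmid\ff$ we have $\chi_{\ff v}(\mathfrak a)=\chi_\ff(\mathfrak a)-\chi(v)\chi_\ff(\mathfrak av^{-1})$.
By the lemma, $X_p(\chi)$ depends, up to $\sim$, only on the set $S$ of primes dividing $\ff$, and adding $v$ to $S$ multiplies it by $1-\chi(v)$.
The same holds for $L_\ff(0,\chi)$. Therefore
\begin{center}
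{\em it suffices to prove {\rm(\ref{goal})} for one set $S$ consisting of non-split primes,}
\end{center}
and we may take this set as large as we like.
Put $S':=S-\{\fp\}$, and let $\varpi_v$ denote a uniformizer at $v$.

Let $\fl\nmid pq$ be a prime of $F$ that splits in $K$.
Let $\mathcal W\subset\A^\times$ be a union of cosets of $\prod_{v\ne\fp}\OO_v^\times$, one in each narrow class, whose components above $q$ are units.
For a function $\Psi$ on a space on which $\A^\times$ acts, put
\[ \Psi^{\mathcal W}(x):=\int_{\mathcal W}\chi(t)\Psi(t^{-1}x)\,dt. \]

\begin{lmm}\label{tate}
Let $\Psi=\bigotimes\Psi_v$ be a rational-valued Schwartz function on $\A_f$ with
\[ \Psi_\fp=\chi_\fp\one_{\OO_\fp^\times},\qquad \Psi_v=\chi_v\one_{\varpi_v\OO_v^\times}\ \ (v\in S'),\qquad \Psi_v=\one_{\OO_v}\ \ (v\notin S\cup\{\fq,\fl\}). \]
Suppose that $\Psi_\fq$ is a function on $\OO_\fq/\fq\OO_\fq$ with sum zero. Then
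\[ I^\pm(\Psi^{\mathcal W})\sim-\Psi_\fq(0)\Psi_\fl(0)X_p(\chi). \]
\end{lmm}

\begin{proof}
Averaging over units replaces $\Psi_\fq$ by $\Psi_\fq(0)(\one_{\OO_\fq}-q\one_{\fq\OO_\fq})/(1-q)$.
It replaces $\Psi_\fl$ by a finite sum $\sum a_k\one_{\fl^k\OO_\fl}$ with $\sum a_k=\Psi_\fl(0)$.
Since $\chi$ is trivial on $F^\times$, we obtain
\[ \Psi^{\mathcal W}=\frac{\Psi_\fq(0)}{1-q}\sum_ka_k\Psi_{\mathcal B_k}, \]
where $\mathcal B_k$ consists of the inverses of the ideals $(t)\,\fl^k\prod_{v\in S'}v$ for $t\in\mathcal W$. Now apply Lemma \ref{smooth}.
\end{proof}

\section{Proof of the main theorem}\label{sec3}

\subsection{The period $\beta$ on a Shimura curve}

Take a two-dimensional anti-hermitian space over $K$ with signature $\Xi+\Xi'$ which is anisotropic at $\fp$.
Its Shimura curve is a moduli space of polarized abelian varieties with a $K$-action of type $\Xi+\Xi'$.
Kudla, Rapoport and Zink \cite[\S1.2]{KRZ} prove that the Rapoport--Zink uniformization of this curve is a uniformization by Drinfeld's half plane for $F_\fp$.
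For a small level, this gives the following.
\begin{enumerate}
\item[(U1)] There is a totally definite quaternion algebra $B$ over $F$, split at $\fp$ and split by $K$.
Let $\Omega$ be the conic of $B$ over $\Cp$ minus its $F_\fp$-points.
A connected component $X/\oq$ of the Shimura curve satisfies $X(\Cp)=\Gamma_0\backslash\Omega$, for a torsion-free $\fp$-arithmetic subgroup $\Gamma_0\subset B^\times/F^\times$.
\item[(U2)] There is an abelian variety $\bar A_*$ over $\overline{\mathbb F}_p$ with $\mathrm{End}_K(\bar A_*)\otimes\Q=B\otimes_FK$.
The abelian variety $\mathcal A_z$ at $z\in\Omega$ comes with a $K$-linear quasi-isogeny between its reduction mod $p$ and $\bar A_*$.
These data are equivariant for a group $B^1_0$ of elements of norm one, defined by congruence conditions at the other primes above $p$.
\item[(U3)] Let $M$ be the $\id$-eigenspace of $H^1_{\mathrm{cris}}(\bar A_*)\otimes\Cp$.
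The quasi-isogenies identify the $\id$-eigenspace of $H^1_{\mathrm{dR}}(\mathcal A_z)$ with $M$, horizontally for the Gauss--Manin connection.
The Hodge line defines an equivariant \'etale map $\pi\colon\Omega\to\mathbb P(M)$ \cite[5.15--5.17]{RZ}.
\end{enumerate}

Write $B=K+Kj$, where $ja=\bar aj$ and $j^2=\xi\in F$ is totally negative. We split $B$ over $K$ by
\[ a+bj\mapsto\begin{pmatrix}a&b\xi\\ \bar b&\bar a\end{pmatrix}. \]
This identifies the conic over $K$ with $\mathbb P^1$, with coordinate $w$.
The fixed points $0$ and $\infty=j(0)$ of $K^\times$ lie in $\Omega$.

\begin{prp}\label{tangent}
Let $h\ne0$ be a meromorphic function on $\Omega$, invariant under a $\fp$-arithmetic subgroup of $B^\times/F^\times$, whose zeros and poles lie in $B^\times\cdot0$.
Suppose that the leading terms of $h$ at $0$ and at $\infty$ are $a_0w^m$ and $a_\infty w^m$.
Then $a_0/a_\infty\equiv\beta^{2m}\bmod\oq^\times$.
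\end{prp}

\begin{proof}
As $M$ is a simple module over $B\otimes_F\Cp$, the line $\mathbb P(M)$ is the conic of $B$.
Its $\oq$-structure comes from any $\oq$-form of $M$ that is stable under $B$.

Let $z=\gamma(0)$ with $\gamma\in B^\times$. It is fixed by an element $\alpha\in B^1_0\cap\gamma K^\times\gamma^{-1}$ of infinite order.
So $\pi(z)$ is one of the two fixed points of $\alpha$.
The multipliers of $\alpha$ at these two points differ and $\pi$ is \'etale, so $\pi(z)=z$.
Such points accumulate, hence $\pi$ is the inclusion.

Since $\alpha$ fixes $z$, it lifts to $\mathcal A_z$. Thus $K(\alpha)\cong K\times K$ acts on $\mathcal A_z$.
The types of the two factors add up to $\Xi+\Xi'$, so $\mathcal A_z$ is isogenous to $A\times A'$.
In particular $z$ lies over a point of $X(\oq)$.

We now have $M=\Cp\omega+\Cp\omega'$, and the fixed points of $\alpha$ are $z=[\omega]$ and $[\omega']$.
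The isogeny $f$ is an element of $B\otimes_FK$, so $\oq\omega+\oq\beta\omega'$ is a $B$-stable form of $M$.
Hence the coordinate $w_z:=w\circ\gamma^{-1}$ is, up to an algebraic factor, the parameter $x$ of the line $[\omega+x\beta\omega']$.

Let $u$ be a local parameter on $X$ at the image of $z$, defined over $\oq$.
The Gauss--Manin connection is defined over $\oq$, so the Hodge line is $[\omega+(au+O(u^2))\omega']$ with $a\in\oq$. We have $a\ne0$ because $\pi$ is \'etale. Therefore
\begin{equation}\label{du}
(du/dw_z)(z)\equiv\beta\mod\oq^\times.
\end{equation}

Finally, $h$ is a rational function on a finite \'etale cover of $X_{\Cp}$, and this cover descends to $\oq$.
The divisor of $h$ is defined over $\oq$, so $h=Ch_0$ with $C\in\Cp^\times$ and $h_0$ defined over $\oq$.
Applying (\ref{du}) with $\gamma=1$ gives $a_0\equiv C\beta^m$.
Applying it with $\gamma=j$, for which $w_z=\xi/w$, gives $a_\infty\equiv C\beta^{-m}$.
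\end{proof}

\subsection{Matching test functions}

We choose $S$ so that $S'\ne\emptyset$ and $\xi$ is a unit at every inert prime outside $S$. We then choose $q$, $\fq$, $\fl$ and $\mathcal W$ as in \S\ref{secX}.

Let $G=\mathrm{PGL}_2$ over $F$, with diagonal torus $T=\mathbb G_m$ acting by $z\mapsto tz$.
The affine variety $Y=G/T$ consists of the ordered pairs $\ell=(r,s)$ of distinct points of $\mathbb P^1$.
Put $\ell_0=(0,\infty)$ and $\kappa(\ell)=r/s$.

Similarly let $G'$ and $T'$ be the algebraic groups $B^\times/F^\times$ and $K^\times/F^\times$, and put $Y'=G'/T'$.
Our splitting of $B$ identifies $Y'$ with $Y$ over $K$, and
\[ \kappa((1+bj)\ell_0)=\xi b\bar b. \]
The points of $Y'(F)$ are $j\ell_0$ and the $(1+bj)\ell_0$ with $b\in K$.
An element $t\in T'(F)$ acts by $b\mapsto(t/\bar t)b$.
By Hilbert 90, each non-empty fibre of $\kappa$ over $F^\times$ is a single free $T'(F)$-orbit.
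The same holds over $F_v$ for the fibres over $F_v-\{0,1\}$.

At each split prime $v$ we choose an embedding $K\to F_v$ and use it to identify $G',T',Y'$ with $G,T,Y$.
At each non-split prime we give $T'(F_v)$ volume $1$.

We now define functions $\varphi=\bigotimes\varphi_v$ on $Y(\A)$ and $\varphi'=\bigotimes\varphi'_v$ on $Y'(\A)$, locally constant with compact support. At all split primes we take $\varphi'_v=\varphi_v$.
\begin{enumerate}
\item[(a)] For $v\notin S\cup\{\fq,\fl\}$, let $\varphi_v=\one_{Y(\OO_v)}$.
If $v$ is inert, let $\varphi'_v$ be the characteristic function of $(\OO_{K_v}+\OO_{K_v}j)^\times\ell_0$.
\item[(b)] For $v\in S'$, let $\varphi'_v$ be the characteristic function of $\{\kappa\in\varpi_v^2\OO_v\}$.
Let $\varphi_v$ be supported on the pairs $(r,1/u)$ with $r,u\in\varpi_v\OO_v$, where it is given by
\[ \varphi_v(r,1/u)=\tfrac12\bigl(\chi_v(r)\one_{\varpi_v\OO_v^\times}(r)+\chi_v(\xi u)\one_{\varpi_v\OO_v^\times}(u)\bigr). \]
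\item[(c)] On $Y(\mathbb F_q)$ put $\vartheta(r,s)=(\delta_0-\delta_1)(r)\,(\delta_\infty-\delta_{-1})(s)$, and let
\[ \theta=\sum_{g\in G(\OO/\fq)}\vartheta(g^{-1}\ell_0)\,g\ \in\ \Z[G(\OO/\fq)]. \]
The rows and columns of $\vartheta$ have sum zero.
So $\theta$ is killed on the left by the sum of the upper unipotent elements, and by the sum of the lower ones.
Let $\varphi^0_\fq$ be the characteristic function of $\{\ell\equiv\ell_0\bmod\fq\}$, and put $\varphi_\fq=\theta\varphi^0_\fq$. Then $\varphi_\fq(\ell_0)=q-1$.
\item[(d)] Let $\varphi_\fl=Q(T_\fl)\one_{Y(\OO_\fl)}$, where $T_\fl$ is the Hecke operator and $Q$ is an integral polynomial to be chosen.
\end{enumerate}
Put $\varphi_*:=\varphi_\fq(\ell_0)\varphi_\fl(\ell_0)=\varphi'(\ell_0)$. For $\kappa\in F_v-\{0,1\}$ define
\[ O_v(\kappa):=\int_{F_v^\times}\chi_v(t)\,\varphi_v(t,t/\kappa)\,dt. \]

\begin{lmm}\label{match}
Let $v\ne\fp$. If $\kappa=\kappa(\ell)$ for some $\ell\in Y'(F_v)$, then $O_v(\kappa)=\int_{T'(F_v)}\varphi'_v(t\ell)\,dt$. Otherwise $O_v(\kappa)=0$.
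\end{lmm}

\begin{proof}
At a split prime this is the definition.
For $v\in S'$ we have $O_v(\kappa)=\frac12(1+\chi_v(\xi\kappa))\one_{\varpi_v^2\OO_v}(\kappa)$, as required.

Let $v\notin S$ be inert, and put $m=\mathrm{ord}_v\kappa$.
The pair $(t,t/\kappa)$ lies in $Y(\OO_v)$ exactly when $\mathrm{ord}_vt$ lies between $0$ and $m$ and $\kappa\not\equiv1\bmod v$.
So $O_v(\kappa)$ is $1$ if $m$ is even and $\kappa\not\equiv1$, and is $0$ otherwise.
On the other side, $\kappa$ has the form $\xi b\bar b$ exactly when $m$ is even, and then $\varphi'_v((1+bj)\ell_0)=1$ exactly when $\kappa\not\equiv1$.
\end{proof}

Put $O(\kappa)=\prod_{v\ne\fp}O_v(\kappa)$. These are rational numbers with bounded denominators. Our series is
\[ \Sigma:=\sum_{\kappa\in F,\ \kappa\ll0}O(\kappa)\log_p\kappa. \]
To see that it converges, note that $1/(\kappa-1)=s/(r-s)$ is regular on $Y$.
For the non-zero terms this number lies in a fixed fractional ideal of $\OO[1/\fp]$, and it is bounded at the real places.
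So for each $\varepsilon>0$ only finitely many non-zero terms have $|\kappa-1|_p\ge\varepsilon$.

\subsection{Two evaluations of $\Sigma$}

\begin{prp}\label{nonsplit}
There is a non-zero integral polynomial $Q_1$ such that, if $Q_1\mid Q$, then
\[ \Sigma\sim2^{2-d-|S|}\varphi_*\,L_\ff(0,\chi)\log_p\beta. \]
\end{prp}

\begin{proof}
Fix a compact open subgroup $\mathcal U'\subset G'(\A)$, maximal at $\fl$, that fixes $\varphi'$ for every $Q$.
For $g\in G'(\A)/\mathcal U'$ consider
\[ \Theta_g(w)=\prod_{\ell=(r,s)\in Y'(F)}\Bigl(\frac{w-r}{w-s}\Bigr)^{\varphi'(g^{-1}\ell)}, \]
where each factor is normalized to be $1$ at a fixed general point of $\Omega$.
The $\ell$ that occur form finitely many orbits under the $\fp$-arithmetic group $\mathrm{Stab}_{G'(F)}(g)$.
So $\Theta_g$ converges, as for the theta functions of Manin and Drinfeld \cite{MD}.

Let $\mathcal M$ be the field of meromorphic functions on $\Omega$, and put $\mathcal F'=\Z[G'(\A)/\mathcal U']$.
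Then $\Theta\colon\mathcal F'\to\mathcal M^\times/\Cp^\times$ is $G'(F)$-equivariant.
The obstruction to lifting it equivariantly to $\mathcal M^\times$ lies in
\[ \mathrm{Hom}(H_1(G'(F),\mathcal F'),\Cp^\times). \]
This $H_1$ is a finite sum of abelianizations of $\fp$-arithmetic groups, hence finitely generated.
So it is killed by $Q_1(T_\fl)$ for some $Q_1\ne0$.
The map $\Theta$ for $Q$ is the composite of $Q(T_\fl)$ with the map $\Theta$ for the polynomial $1$.
Thus, if $Q_1\mid Q$, each $\Theta_g$ is invariant under the stabilizer of $g$.

Take $g=t\in T'(\A)$. Since $S'\ne\emptyset$ we have $\varphi'(t^{-1}j\ell_0)=0$.
So the only factor with a zero or a pole at $0$ or $\infty$ is a constant times $w^{\varphi_*}$.
Proposition \ref{tangent} gives
\[ \sum_{\ell\ne\ell_0,\,j\ell_0}\varphi'(t^{-1}\ell)\log_p\kappa(\ell)\sim2\varphi_*\log_p\beta. \]
Integrate this over the compact group $T'(F)\backslash T'(\A)$. The integral is a finite sum with rational weights.

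If $\kappa\ll0$ and $O(\kappa)\ne0$, then $\kappa/\xi$ is a local norm at every place other than $\fp$, hence a global norm.
By Lemma \ref{match}, the left side therefore unfolds to $\Sigma$.

It remains to compute the volume. Let $e$ be the number of primes ramified in $K/F$.
At each of them the image of $\OO_{K_v}^\times$ has index $2$ in $T'(F_v)$. Thus
\[ \mathrm{vol}(T'(F)\backslash T'(\A))=2^{-e}\frac{h_K}{h_F\,[\OO_K^\times:\OO^\times]}=2^{1-d-e}L(0,\chi)=2^{1-d-|S|}L_\ff(0,\chi). \]
Here the second equality is the class number formula, and the third holds because the Euler factor removed at an inert prime is $2$.
\end{proof}

\begin{prp}\label{split}
There is a non-zero integral polynomial $Q_2$ such that, if $Q_2\mid Q$, then
\[ \Sigma\sim2^{2-d-|S|}\varphi_*\,X_p(\chi). \]
\end{prp}

We prove this in \S\ref{sec4}.

\begin{proof}[Proof of Theorem \ref{main}]
Take $Q=(Q_1Q_2)^2$. By the two propositions, (\ref{goal}) follows once we know that $\varphi_\fl(\ell_0)\ne0$.

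The operator $T_\fl$ is self-adjoint for an invariant measure on $Y(F_\fl)$, and $\varphi_\fl$ is constant on $Y(\OO_\fl)$.
So $\varphi_\fl(\ell_0)$ is a positive multiple of $\|(Q_1Q_2)(T_\fl)\one_{Y(\OO_\fl)}\|^2$.
This norm is not zero.
Indeed, view $\ell$ as a geodesic in the Bruhat--Tits tree.
Then $T_\fl^k\one_{Y(\OO_\fl)}$ is non-zero on the geodesics at distance $k$ from the base vertex, and zero on those further away.
\end{proof}

\section{On the winding cocycle}\label{sec4}

\subsection{The cocycle and its vanishing}

Let $G^+\subset G(F)$ be the subgroup with totally positive determinant. It acts on the product $\mathcal H^d$ of upper half planes.
For $\ell=\gamma\ell_0\in Y(F)$ with $\gamma\in G^+$, put
\[ Z_\ell=\{z\in\mathcal H^d\mid\mathrm{Re}(\gamma^{-1}z)=0\}. \]
This is the product of the $d$ geodesics from $r$ to $s$.
If the boundary of a $d$-chain $\sigma$ misses $Z_\ell$, let $\sigma\cdot Z_\ell\in\Z$ be the degree at $0$ of the map $\mathrm{Re}(\gamma^{-1}z)\colon\sigma\to V$.

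Call a Lipschitz singular simplex \emph{admissible} if its vertices have trivial stabilizer in $G^+$ and its faces of dimension $<d$ miss every $Z_\ell$.
The cone over an admissible chain, with apex outside a null set, is admissible by a dimension count.
So the admissible chains form a free resolution of $\Z$ over $G^+$.

Let $\varphi^0$ be $\varphi$ with $\varphi_\fq$ replaced by $\varphi_\fq^0$.
Fix a compact open subgroup $\mathcal U=\prod\mathcal U_v\subset G(\A)$ fixing $\varphi^0$.
We take $\mathcal U_\fq$ to be the principal congruence subgroup of level $\fq$, and $\mathcal U_v=G(\OO_v)$ for $v\notin S\cup\{\fq\}$. Put
\[ \mathcal C=\bigl(C^\infty(\mathbb P^1(F_\fp),\Z)/\Z\bigr)\otimes\Z_{(p)}[G(\A)/\mathcal U], \]
where $C^\infty$ denotes locally constant functions. We write the elements of $\mathcal C$ as functions $H(z,g)$.
For an admissible $d$-chain $\sigma$ define
\begin{equation}\label{mu}
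\mu(\sigma)(H)=\sum_{\ell=(r,s)\in Y(F)}(\sigma\cdot Z_\ell)\sum_g\varphi^0(g^{-1}\ell)\bigl(H(r,g)-H(s,g)\bigr).
\end{equation}
The three factors confine $\ell$ to compact subsets of $Y(F\otimes\mathbb R)$, $Y(\A)$ and $Y(F_\fp)$ respectively.
As $Y$ is affine, the sum is finite.
Thus $\mu$ is a $G^+$-equivariant $d$-cocycle with values in $\mathcal C^\vee=\mathrm{Hom}(\mathcal C,\Z_{(p)})$.

\begin{lmm}\label{cob}
There is a non-zero integral polynomial $Q_2$ with the following property.
If $Q_2\mid Q$, then $\mu(\sigma)=\lambda(\partial\sigma)$ for a $G^+$-equivariant $(d-1)$-cochain $\lambda$ with values in $\mathcal C^\vee$.
\end{lmm}

\begin{proof}
The tree of $G(F_\fp)$ gives the standard exact sequence
\[ 0\to\Z[\text{vertices}]\to\Z[\text{oriented edges}]/(e+\bar e)\to C^\infty(\mathbb P^1(F_\fp),\Z)/\Z\to0. \]
By Shapiro's lemma and the finiteness properties of arithmetic groups, $H^d(G^+,\mathcal C^\vee)$ is therefore finitely generated over $\Z_{(p)}$ (cf.\ \cite{Sp}).
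So it is killed by $Q_2(T_\fl)$ for some $Q_2\ne0$.
The cocycle $\mu$ for $Q$ is the image under $Q(T_\fl)$ of the cocycle for the polynomial $1$.
\end{proof}

We fix such $Q$ and $\lambda$.

\subsection{The contribution of a cusp}

Let $\Lambda=E\ltimes\OO\subset G^+$, and write $\bt_v$ for the translation $z\mapsto z+v$.
Let $\mathcal C_0\subset\mathcal C$ consist of the functions $H$ such that
\begin{itemize}
\item $H(z,g)=0$ for $z$ near $\infty$;
\item $H(z,g)=0$ unless $g_v\in G(\OO_v)$ for all $v\mid q$;
\item $H$ is killed by the sum of the upper unipotent elements of $G(\OO/\fq)$.
\end{itemize}
This module is $\Lambda$-stable. If $v\in\OO$ is prime to $\fq$, formula (\ref{inv}) inverts $1-\bt_v$ on it.

Call $\ell$ \emph{vertical} if $\infty\in\{r,s\}$, and split (\ref{mu}) accordingly as $\mu=\mu^{\mathrm v}+\mu^{\mathrm{nv}}$.
Reversing $\ell$ multiplies $\sigma\cdot Z_\ell$ by $(-1)^d$. So for $H\in\mathcal C_0$ we have
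\begin{align}
\mu^{\mathrm v}(\sigma)(H)&=\sum_{b\in F}\deg(\mathrm{Re}\,\sigma,b)\,\Psi_H(b),\label{vert}\\
\Psi_H(b)&:=\sum_gH(b,g)\bigl(\varphi^0(g^{-1}(b,\infty))-(-1)^d\varphi^0(g^{-1}(\infty,b))\bigr).\notag
\end{align}
Here $H\mapsto\Psi_H$ is a $\Lambda$-equivariant map $\mathcal C_0\to\mathcal S_0$.

Choose $z_0\in\mathcal H^d$, and map $V\times V_+$ to $\mathcal H^d$ by $(x,y)\mapsto x+yz_0$.
This map is $\Lambda$-equivariant. We identify $V_+$ with $\{0\}\times V_+$.
Only countably many simplices in $V\times V_+$ will be used.
For $z_0$ outside a null set their images are all admissible, and we call such $z_0$ \emph{generic}.
We then regard $\mu$ and $\lambda$ as cochains on $V\times V_+$.

For a chain $\sigma$, let $\Ray(\sigma)$ be the image of $[1,\infty)\times\sigma$ under $(t,x,y)\mapsto(x,ty)$. We claim:
\begin{itemize}
\item[$(*)$] In a compact subset of $Y(\A_f)$, there are only finitely many non-vertical $\ell\in Y(F)$ such that $Z_\ell$ meets $\Ray(\sigma)$.
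\end{itemize}
Indeed, $1/(r-s)$ is regular on $Y$, so it lies in a fixed fractional ideal.
It is non-zero, and all its conjugates are $O(1/t)$ if $Z_\ell$ meets the ray at time $t$.
Hence $t$ is bounded, and $Z_\ell$ meets a fixed compact set. This proves $(*)$.

We may therefore define a $\Lambda$-equivariant $(d-1)$-cochain by $R(\sigma):=\mu^{\mathrm{nv}}(\Ray(\sigma))$.
Since $\partial\Ray(\sigma)=-\sigma-\Ray(\partial\sigma)$, we have $R(\partial\sigma)=-\mu^{\mathrm{nv}}(\sigma)$. Hence
\begin{equation}\label{prim}
(\lambda+R)(\partial\sigma)=\mu^{\mathrm v}(\sigma).
\end{equation}

Write $[v_0,\dots,v_m]$ for an affine simplex in $V_+$, and put
\[ \Delta_0=\sum_j\mathrm{sgn}\det(\bm v_j)\,[v_{j1},\dots,v_{jd}]. \]
This chain is a cycle modulo $E$, and it generates $H_{d-1}(V_+/E,\Z)$.

Suppose that $H\in\mathcal C_0$ is supported on $z\in\OO_\fp^\times$.
For any of our cochains, its value on $\psi H$ is a $\Z_{(p)}$-valued linear form in the locally constant function $\psi$ on $\OO_\fp^\times$.
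It is thus a measure, and we can evaluate it at $\psi=\log_p$.

\begin{lmm}\label{cusp}
Let $H\in\mathcal C_0$ be $E$-invariant and supported on $z\in\OO_\fp^\times$.
Let $\Delta$ be a Lipschitz chain in $V_+$ that is homologous modulo $E$ to $\epsilon\Delta_0$, where $\epsilon=\pm1$.
Suppose that $z_0$ is generic, and that $\eta=\mathrm{Re}\,z_0$ is sufficiently small, with direction sufficiently close to $\pm e_1$. Then
\[ (\lambda+R)(\Delta)(H\log_p)\sim-\epsilon\,I^\pm(\Psi_H). \]
\end{lmm}

\begin{proof}
Put $\lambda'=\lambda+R$. For $u\in E$ we have $u(\psi H)=(u\psi)H$, and $u\log_p-\log_p$ is the constant $-\log_pu$.
Consequently
\begin{equation}\label{unit}
m(u\log_p-\log_p)\sim0\quad\text{for every $\Z_{(p)}$-valued measure $m$ on $\OO_\fp^\times$.}
\end{equation}

We first reduce to $\Delta=\Delta_0$. Write $\Delta-\epsilon\Delta_0=\partial\Delta_1+\sum_u(u-1)\Delta_u$, a finite sum.
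The terms $(u-1)\Delta_u$ contribute $\sim0$ by (\ref{unit}).
By (\ref{prim}) and (\ref{vert}), the term $\partial\Delta_1$ contributes $0$.
Indeed, the real part of $\Delta_1$ is small, while $\Psi_H|_F$ is supported on the non-zero elements of a lattice.

Next we construct a chain with boundary $\Delta_0$.
Let $P(v_0,\dots,v_k)$ be the parallelepiped in $V$, triangulated as the shuffle product of the segments $[0,v_i]$. Then
\[ \partial P(v_0,\dots,v_k)=\sum_i(-1)^i(\bt_{v_i}-1)P(v_0,\dots,\widehat{v_i},\dots,v_k), \]
where the empty parallelepiped is the point $0$.
For the ordered generators $\bm v=(v_0,\dots,v_m)$ of a cone of the fan and $H'\in\mathcal C_0$, put
\[ \mathbf h(\bm v;H')=\sum_{k=0}^m(-1)^k\bigl(P(v_0,\dots,v_k)\times[v_k,\dots,v_m]\bigr)\otimes\prod_{i\le k}(\bt_{-v_i}-1)^{-1}H'. \]
We view this in the $\Lambda$-coinvariants of (chains)$\,\otimes\,\mathcal C_0$, on which $\lambda'$ and $\mu^{\mathrm v}$ are defined.
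There we have $\mathbf h(u\bm v;uH')=\mathbf h(\bm v;H')$ for $u\in E$.
Moreover, each factor $\bt_{v_i}-1$ in $\partial P$ cancels the corresponding inverse.
In $\partial\mathbf h$, the faces that omit $v_k$ from the $k$-th term cancel in consecutive pairs, except for one face with $k=0$.
The other faces make up $-\mathbf h(\partial\bm v;H')$. Thus
\[ \partial\mathbf h(\bm v;H')+\mathbf h(\partial\bm v;H')=[\bm v]\otimes H'. \]
Now $\partial\Delta_0=\sum_u(u-1)\sigma_u$, where the $\sigma_u$ are combinations of ordered faces of the fan. With (\ref{prim}) we obtain
\begin{equation}\label{two}
\lambda'(\Delta_0)(\psi H)=\mu^{\mathrm v}(\mathbf h(\Delta_0;\psi H))+\sum_u\lambda'\bigl(\mathbf h(\sigma_u;(u^{-1}\psi-\psi)H)\bigr).
\end{equation}
At $\psi=\log_p$ the last sum is $\sim0$ by (\ref{unit}).

We compute the first term by (\ref{vert}).
The real part of $(x,y)$ is $x+y\eta$, where $y$ stays in a compact set.
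The points $b$ that matter lie in one lattice, independent of $\psi$, and in a bounded region.
By our assumption on $\eta$, the point $b-y\eta$ lies in no parallelepiped of dimension $<d$.
It lies in the parallelepiped of $\bm v_j$ exactly when $b\in P_j^\pm$.
So only the top term of each $\mathbf h(\bm v_j;\psi H)$ contributes, namely
\[ -\bigl(P(\bm v_j)\times[v_{jd}]\bigr)\otimes\prod_{i=1}^d(1-\bt_{-v_{ji}})^{-1}(\psi H). \]
Its degree at $b$ carries the sign $\mathrm{sgn}\det(\bm v_j)$, which cancels the sign in $\Delta_0$.
By (\ref{nu}), the first term of (\ref{two}) is $-\int\psi\,d\nu^\pm_{\Psi_H}$.
\end{proof}

\subsection{Proof of Proposition \ref{split}}

Take
\[ H=\chi_\fp\one_{\OO_\fp^\times}\otimes\int_{\mathcal W}\chi(t)\,t\theta\,dt, \]
where $\theta$ is viewed in $\Z[G(\A)/\mathcal U]$.
Let $\bw\in G^+$ be the map $z\mapsto-1/z$.
By the properties of $\theta$ in (c), both $H$ and $\bw H$ are rational multiples of elements of $\mathcal C_0$.
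They are $E$-invariant because $\chi$ is trivial on $F^\times$. Moreover
\[ \sum_gH(z,g)\varphi^0(g^{-1}\ell)=(\chi_\fp\one_{\OO_\fp^\times})(z)\,\varphi^{\mathcal W}(\ell). \]

Choose a generic $z_0$ near $(i,\dots,i)$ whose real part is small, with direction close to $e_1$.
The real part of $-1/z_0$ is then small, with direction close to $-e_1$.
The element $\bw$ maps $yz_0$ to $y^{-1}(-1/z_0)$, and inversion acts on $H_{d-1}(V_+/E,\Z)$ by $(-1)^{d-1}$.

We apply Lemma \ref{cusp} to $(H,\Delta_0,z_0)$ and to $(\bw H,\Delta_0^{-1},-1/z_0)$, and add the results.
Since $\bw(H\log_p)=-(\bw H)\log_p$ and $\lambda$ is $G^+$-equivariant, the two terms involving $\lambda$ cancel.
Writing $R'$ for the cochain $R$ attached to $-1/z_0$, we get
\begin{equation}\label{sum}
R(\Delta_0)(H\log_p)+R'(\Delta_0^{-1})((\bw H)\log_p)\sim-I^+(\Psi_H)-(-1)^{d-1}I^-(\Psi_{\bw H}).
\end{equation}

\medskip\noindent\emph{The right side of {\rm(\ref{sum})}.}
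Since $S'\ne\emptyset$, the function $\varphi$ vanishes on pairs with $r=\infty$ or $s=0$. Hence
\begin{align*}
\Psi_H(b)&=(\chi_\fp\one_{\OO_\fp^\times})(b)\,\varphi^{\mathcal W}(b,\infty),\\
(-1)^{d-1}\Psi_{\bw H}(b)&=(\chi_\fp\one_{\OO_\fp^\times})(-b)\,\varphi^{\mathcal W}(0,-1/b).
\end{align*}
The first function is $2^{-|S'|}\Psi^{\mathcal W}$ for a function $\Psi$ as in Lemma \ref{tate}, with $\Psi_\fq(0)\Psi_\fl(0)=\varphi_*$.
The second has the same form with $\mathcal W^{-1}$ in place of $\mathcal W$, multiplied by the sign
\[ \chi_\fp(-1)\prod_{v\in S'}\chi_v(-\xi). \]
We have $\chi_\fp(\xi)=1$ because $B$ splits at $\fp$, and $-\xi$ is a local norm at every place outside $S$.
So this sign is $1$ by the product formula.
By Lemma \ref{tate}, the right side of (\ref{sum}) is $\sim2^{2-|S|}\varphi_*X_p(\chi)$.

\medskip\noindent\emph{The left side of {\rm(\ref{sum})}.}
Let $D$ be the union of the closed cones $\bm v_j$ in $V_+$, oriented as a subset of $V$.
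The chain $\Ray(\Delta_0)$ is the part $D_\ge$ of $D$ beyond $\Delta_0$, with this orientation.
After transport by $\bw$, the second ray becomes the remaining part $D_\le$ with the opposite orientation, and its test function becomes $-H\log_p$.
These two signs cancel. Put $\phi=\chi_\fp\one_{\OO_\fp^\times}\log_p$. Then the left side of (\ref{sum}) equals
\[ \sum_{\ell\not\ni\infty}(D_\ge z_0\cdot Z_\ell)\,\varphi^{\mathcal W}(\ell)(\phi(r)-\phi(s))
+\sum_{\ell\not\ni0}(D_\le z_0\cdot Z_\ell)\,\varphi^{\mathcal W}(\ell)(\phi(r)-\phi(s)). \]
Here the measures may be evaluated on $\log_p$ term by term, by $(*)$ and the uniform continuity of $\phi$.

Fix $0<\varepsilon<1$, so small that $|\kappa-1|_p<\varepsilon$ implies $\chi_\fp(\kappa)=1$.
Consider the non-zero terms with $|\kappa(\ell)-1|_p\ge\varepsilon$, including those with $\kappa=0$ or $\infty$.
They have $r$ or $s$ in $\OO_\fp^\times$, so $\ell$ lies in a compact subset of $Y(\A_f)$.
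By $(*)$ they are finite in number. Each lies in $\Q\log_pF^\times$, so we may discard them.

For the other terms we have $r,s\in F^\times$ and
\[ \phi(r)-\phi(s)=(\chi_\fp\one_{\OO_\fp^\times})(r)\log_p\kappa. \]
The weight $(\chi_\fp\one_{\OO_\fp^\times})(r)\,\varphi^{\mathcal W}(\ell)$ is constant on $E$-orbits. Computing the degree in each of the $d$ factors, we find
\[ \sum_{u\in E}Dz_0\cdot Z_{u\ell}=V_+z_0\cdot Z_\ell=\prod_\iota\frac{\mathrm{sgn}\,\iota(r)-\mathrm{sgn}\,\iota(s)}{2}. \]
This equals $\chi_\infty(r)$ if $\kappa\ll0$, and $0$ otherwise.
So for $\kappa\ll0$ the coefficient of $\log_p\kappa$ is
\[ \sum_{r\in(F^\times\cap\,\OO_\fp^\times)/E}\chi_\infty(r)\chi_\fp(r)\,\varphi^{\mathcal W}(r,r/\kappa)
=\sum_r\int_{r\mathcal W^{-1}}\chi(t)\,\varphi(t,t/\kappa)\,dt. \]
The sets $r\mathcal W^{-1}$ cover $\A^\times$ exactly once for each of the $2^d$ signatures of $r$. Hence this coefficient is $2^dO(\kappa)$.

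Only finitely many terms of $\Sigma$ have $|\kappa-1|_p\ge\varepsilon$, and they too lie in $\Q\log_pF^\times$.
Therefore the left side of (\ref{sum}) is $\sim2^d\Sigma$, and
\[ 2^d\,\Sigma\sim2^{2-|S|}\varphi_*X_p(\chi). \]
This proves Proposition \ref{split}, and with it Theorems \ref{main} and \ref{rec}. \qed

\end{document}
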